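\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{speed}{Theorem \ref{T:speed}}
\newtheorem*{sharpness}{Theorem \ref{T:sharp}}
\newtheorem*{resistance}{Theorem \ref{T:res}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\numberwithin{equation}{section}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\En}{\mathcal E}

\begin{document}
\title{Growth and speed of random walk on planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a planar graph in which every ball of radius $n$ has order $n^d$ vertices, with $d>2$. We prove the conjecture of Benjamini and Papasoglu that simple random walk on $\Gamma$ is subdiffusive. From any starting vertex, the expected displacement after $t$ steps is $O(t^\alpha)$ for some $\alpha<\min\{1/2,\,2/(d+1)\}$. This threshold is sharp for every $d>2$.
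\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be an infinite, connected, locally finite simple graph. Write $B(v,n)$ for the set of vertices within distance $n$ of $v$, and $V(v,n)$ for its cardinality. As in \cite{BP}, we call $\Gamma$ \emph{doubling} if $V(u,2n)\le CV(v,n)$ for some constant $C$, all vertices $u,v$ and all $n\ge1$. The degrees are then bounded, and the functions $V(v,\cdot)$ agree up to a constant factor. We fix one of them and call it $V(n)$.

We write $a\lesssim b$ if $a/b$ is bounded by a constant, and $a\asymp b$ if also $b\lesssim a$. The graph has \emph{uniform growth of degree $d$} if $V(v,n)\asymp n^d$ for all $v$ and $n\geq 1$. Such a graph is doubling.

\begin{Def}
Let $X_t$ be simple random walk on $\Gamma$, and let $\E_v$ denote expectation when $X_0=v$. The walk is \emph{subdiffusive} if there is $\alpha<1/2$ such that $\E_v\dist(v,X_t)\lesssim t^\alpha$ for all $v$ and $t$.
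\end{Def}

Benjamini and Papasoglu \cite{BP} showed that in a doubling planar graph each ball of radius $n$ can be cut off from infinity by $O(n)$ nearby vertices. They conjectured that these bottlenecks make the walk subdiffusive on every planar graph of uniform growth of degree $d>2$, and they asked for the exponent. Put
$$\alpha(d)=\min\Big\{\frac12,\ \frac2{d+1}\Big\}.$$
We prove the conjecture in the following form.

\begin{speed}
Let $\Gamma$ be a doubling planar graph with $V(n)\gtrsim n^d$, where $d>2$. Then there are $\alpha<\alpha(d)$ and $C$ such that for every vertex $v$ and every $t\ge1$,
$$\E_v\max_{k\le t}\dist(v,X_k)\le Ct^\alpha .$$
\end{speed}

The square lattice shows that $d>2$ is needed. The number $\alpha(d)$ cannot be lowered.

\begin{sharpness}
For every $d>2$ and $\alpha<\alpha(d)$ there is a planar graph of uniform growth of degree $d$, with a vertex $o$, such that $\E_o\dist(o,X_t)\gtrsim t^\alpha$ for all $t\ge1$.
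\end{sharpness}

So $\alpha(d)$ is the supremum of the speed exponents of planar graphs of uniform growth of degree $d$, and no such graph attains it.

The closest earlier result is due to Lee \cite{L1}. For a \emph{unimodular random} planar graph of uniform growth of degree $d$, he bounded the displacement, averaged over the rooted graph, by $O(t^{1/\max\{2,d-1\}})$. This is subdiffusive only when $d>3$. Ebrahimnejad and Lee \cite{EL} constructed unimodular examples with exponents arbitrarily close to Lee's, which refutes the value $1/d$ suggested in \cite{BP}. To our knowledge the conjecture was open for $2<d\le3$ even in the unimodular setting, and open for every $d$ in the deterministic setting in which it was posed. Theorem \ref{T:sharp} shows that the two settings have different thresholds when $d>3$.

Some uniformity of the growth is necessary: \cite{EL} reports unpublished diffusive examples of Angel and Nachmias whose growth exponent about the root is $3-\epsilon$. Subdiffusivity is known for particular spaces, such as uniform random planar maps \cite{BC,GH} and Sierpi\'nski carpets \cite{Ka}, by arguments that use their special structure.

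\medskip
Theorem \ref{T:speed} rests on a resistance estimate.

\begin{Def}
We denote by $\Res(v,n)$ the effective resistance between $B(v,n)$ and the set of vertices at distance at least $3n$ from $v$.
\end{Def}

Two lower bounds are classical in form. Cutsets of size $O(n)$ give a bound of order $1/n$, and the distance function gives $\Res(v,n)\gtrsim n^2/V(n)$. We improve both by a power.

\begin{resistance}
Let $\Gamma$ be a doubling planar graph. There is $\delta>0$ such that $\Res(v,n)\gtrsim n^{\delta-1}$ for all $v$ and $n$. If moreover $V(n)\gtrsim n^d$ with $d>2$, then $\delta$ can be chosen so that also $\Res(v,n)\gtrsim n^{2+\delta}/V(n)$.
\end{resistance}

This also gives a strict improvement of Lee's exponent, which by \cite{EL} is the most one can ask for.

\begin{Cor}\label{C:uni}
Let $(\Gamma,o)$ be a unimodular random planar graph which almost surely has uniform growth of degree $d>2$, with deterministic constants. Then $\E\dist(o,X_t)\lesssim t^\alpha$ for some $\alpha<1/\max\{2,d-1\}$.
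\end{Cor}

The upper bounds on the speed and Theorem \ref{T:res} remain true if planarity is replaced by the exclusion of any finite minor, or even of a fat minor in the sense of \cite{GP}.

\subsection{Idea of the proof}

Represent the current across an annulus by a random path. The resistance is then roughly the expected size of the intersection of two independent copies, and we study this intersection at every scale. Planarity forces one of two things. Either two copies are likely to meet, or the path is likely to pass close to one fixed geodesic. Otherwise three copies and nine short geodesics would form a $K_{3,3}$ minor.

When the growth is faster than quadratic, the path is therefore concentrated, at each scale, on a very thin set. The sets coming from different scales overlap no more than independent sets would. Averaging over many scales beats the trivial resistance bound by an arbitrarily large constant factor. Since the intersection count is supermultiplicative in the scale, a large constant improves itself to a power.

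To control the walk from a given vertex we use entropy in place of stationarity. The entropy of $X_t$ is $O(\log t)$, so the square root of the heat kernel has small Dirichlet energy at most times. This makes it nearly constant on balls of radius $n$, where $nV(n)\asymp t$, and the resistance estimate can be applied at that scale.

Several ingredients have precedents. Sampling paths from a flow to produce a minor is an idea of Biswal, Lee and Rao \cite{BLR}. The passage from small modulus to power decay comes from the theory of conformal dimension \cite{KL,Ca}; its relation to walk dimension under heat kernel assumptions is studied in \cite{Ch}. Lee \cite{L1,L2} bounds the speed in unimodular graphs by reweighting the metric, and we use the same kind of weight. Entropy increments are used as in \cite{BDKY}. Our examples combine a tiling of the type introduced in \cite{EL} with trees of the type found in \cite{BS}.

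\section{Growth and resistance}

\begin{Def}[\cite{GP}]
A \emph{$\kappa$-fat $K_{h,h}$ minor} consists of a connected set for each vertex of $K_{h,h}$ and, for each edge, a path joining the two corresponding sets and meeting them only at its endpoints. Any two of these sets and paths must be at distance at least $\kappa$, except for a path and a set at one of its ends.
\end{Def}

In this section $\Gamma$ is a doubling graph such that
\begin{equation}\tag{$*$}
\Gamma\text{ has no $\kappa$-fat $K_{h,h}$ minor, for some integers $\kappa\ge1$, $h\ge2$.}
\end{equation}
Planar graphs satisfy $(*)$ with $\kappa=1$, $h=3$. Implied constants depend only on $\kappa$, $h$ and the doubling constant, unless we say otherwise. All scales are positive integers. Fix $D$ such that $V(\lambda r)\le\lambda^DV(r)$ for all integers $\lambda\ge2$, $r\ge1$.

For each $s$ fix a maximal set $N_s$ of vertices with mutual distances greater than $s$. The balls $B(z,s)$, $z\in N_s$, cover $\Gamma$, and the balls $B(z,s/2)$ are disjoint. Hence
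\begin{equation}\label{e:net}
|N_s\cap B(x,r)|\lesssim V(r)/V(s)\qquad(r\ge s).
\end{equation}
In particular, for fixed $\lambda$ the balls $B(z,\lambda s)$, $z\in N_s$, have bounded overlap.

\begin{Def}
For a random finite path $\gamma$ and $z\in N_s$ put
$$p_s(z)=\Pb\big(\gamma\text{ meets }B(z,s)\big),\qquad \En_s(\gamma)=\sum_{z\in N_s}p_s(z)^2 .$$
A \emph{crossing of $(v,R)$} is a path in $B(v,3R)$ from $B(v,R)$ to a vertex at distance $3R$ from $v$. For $s\le R$, let $e(s,R)$ be the infimum of $\En_s(\gamma)$ over all $v$ and all random crossings $\gamma$ of $(v,R)$.
\end{Def}

A crossing of $(v,R)$ has diameter at least $2R$. So it meets $\gtrsim R/s$ of the balls $B(z,s)$, $z\in N_s$, and all of these have their centres in $B(v,4R)$. Thus a random crossing satisfies
\begin{equation}\label{e:length}
\sum_{z\in N_s}p_s(z)\gtrsim R/s .
\end{equation}
By \eqref{e:net} and the Cauchy--Schwarz inequality,
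\begin{equation}\label{e:trivial}
e(s,R)\gtrsim \frac{R^2}{s^2}\,\frac{V(s)}{V(R)} .
\end{equation}

Suppose that a random path $\gamma$ always has diameter at least $6u$, and let $z\in N_u$ have $p_u(z)>0$. Whenever $\gamma$ meets $B(z,u)$, it contains a crossing of $(z,u)$. Choose one by a fixed rule, and condition on $\gamma$ meeting $B(z,u)$. This gives a random crossing $\gamma^z$. For $s\le u$, its hitting probabilities $p_s^z$ vanish outside $B(z,4u)$ and satisfy
\begin{equation}\label{e:cond}
p_s(y)\ge p_u(z)\,p_s^z(y).
\end{equation}

\begin{Lem}\label{L:refine}
Let $s\le u$, and let $\gamma$ be a random path of diameter at least $6u$. For $Y\subset N_u$ put $Y^+=\{y\in N_s:\dist(y,Y)\le4u\}$. Then
$$\sum_{y\in Y^+}p_s(y)\gtrsim\frac us\sum_{z\in Y}p_u(z),\qquad
\sum_{y\in Y^+}p_s(y)^2\gtrsim e(s,u)\sum_{z\in Y}p_u(z)^2 .$$
In particular
\begin{equation}\label{e:mult}
e(s,R)\gtrsim e(s,u)\,e(u,R)\qquad(s\le u\le R/3).
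\end{equation}
\end{Lem}

\begin{proof}
We have $\sum_yp_s^z(y)\gtrsim u/s$ by \eqref{e:length}, and $\sum_yp^z_s(y)^2\ge e(s,u)$ by definition. Sum \eqref{e:cond}, or its square, over $y\in N_s\cap B(z,4u)$ and then over $z\in Y$. The balls $B(z,4u)$ have bounded overlap. For \eqref{e:mult}, take $Y=N_u$.
\end{proof}

The next lemma is the only place where $(*)$ is used. Put $s_0=3\kappa$.

\begin{Lem}\label{L:geodesic}
There is $c_1>0$ with the following property. Let $s_0\le s\le R$, and let $\gamma$ be a random crossing of $(v,R)$. Then either $\En_s(\gamma)\ge c_1$, or there is a geodesic $g\subset B(v,5R/2)$ of length at most $R$ such that
$$\Pb\big(\dist(\gamma,g)\le s\big)\ge c_1 .$$
\end{Lem}

\begin{proof}
Let $\ell=\lfloor R/(10h)\rfloor$. If $\ell<s$ then $R/s$ is bounded, and the first alternative holds by \eqref{e:trivial}. So assume $\ell\ge s$, and suppose that both alternatives fail.

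For $1\le j\le h$ let $x_j(\gamma)$ be the first vertex of $\gamma$ at distance $R+10j\ell$ from $v$. By \eqref{e:net} the set $N_\ell\cap B(v,3R)$ has bounded size. So there are $z_1,\dots,z_h$ in it such that the event
$$\dist(x_j(\gamma),z_j)\le\ell\quad\text{for all }j$$
has probability at least some constant $c_2>0$. The points $z_j$ are at least $8\ell$ apart. Let $\gamma_1,\dots,\gamma_h$ be independent copies of $\gamma$ conditioned on this event. Let $g_{ij}$ be a geodesic from $z_j$ to $x_j(\gamma_i)$, chosen as a function of $\gamma_i$. It has length at most $\ell$ and lies in $B(z_j,\ell)\subset B(v,5R/2)$.

If two paths come within $s$ of each other, then they meet balls $B(z,s)$ and $B(z',s)$ with $z,z'\in N_s$ and $\dist(z,z')\le3s$. Each $z$ has boundedly many such $z'$. Hence for $i\ne i'$,
$$\Pb\big(\dist(\gamma_i,\gamma_{i'})\le s\big)\lesssim c_2^{-2}\,\En_s(\gamma)\le c_1c_2^{-2}.$$
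Since $g_{ij}$ is independent of $\gamma_{i'}$, we also have
$$\Pb\big(\dist(g_{ij},\gamma_{i'})\le s\big)\le c_1c_2^{-1}.$$
If $c_1$ is small enough, there is thus an outcome in which $\gamma_{i'}$ is at distance more than $s$ from $\gamma_i$ and from $g_{ij}$, for all $i\ne i'$ and all $j$. Fix such an outcome. As $h\ge2$, every $z_j$ is at distance more than $s$ from every $\gamma_i$.

Follow $g_{ij}$ from $z_j$ to its first vertex $y_{ij}$ at distance $\kappa$ from $\gamma_i$. Let $T_j$ be the union over $i$ of these initial segments. Let $P_{ij}$ be a path of length $\kappa$ from $y_{ij}$ to $\gamma_i$. Each $T_j$ is connected and at distance at least $\kappa$ from each $\gamma_i$. For $i\neq i'$, the path $P_{ij}$ is at distance more than $s-2\kappa\ge\kappa$ from $\gamma_{i'}$ and from $P_{i'j}$. Finally, $T_j$ and the paths $P_{ij}$ lie in $B(z_j,\ell+\kappa)$, and these balls are at least $6\ell-2\kappa\geq\kappa$ apart. So the sets $\gamma_i$, $T_j$ and the paths $P_{ij}$ form a $\kappa$-fat $K_{h,h}$ minor, contrary to $(*)$.
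\end{proof}

\begin{Lem}\label{L:thin}
Let $s_0\le s\le R$ and $M=V(R)/V(s)$. Then $e(s,R)\gtrsim s/R$. Moreover, for every random crossing of $(v,R)$ there is a set $Z\subset N_s\cap B(v,4R)$ with
$$|Z|\lesssim R/s+\sqrt M,\qquad \sum_{z\in Z}p_s(z)\gtrsim1 .$$
\end{Lem}

\begin{proof}
In the second alternative of Lemma \ref{L:geodesic}, let $Z$ consist of the points of $N_s\cap B(v,4R)$ within $2s$ of $g$. Then $|Z|\lesssim R/s$ and $\sum_Zp_s\ge c_1$, so $\En_s(\gamma)\gtrsim s/R$ by Cauchy--Schwarz.

In the first alternative the bound on $\En_s(\gamma)$ is clear. Let $Z$ consist of the $\lceil\sqrt M\rceil$ points of $N_s\cap B(v,4R)$ with the largest values of $p_s$, or of all its points if there are fewer. Put $\sigma=\sum_Zp_s$. There are $\lesssim M$ remaining points, and each has $p_s\le\sigma/\sqrt M$. Therefore $c_1\le\En_s(\gamma)\lesssim\sigma+\sigma^2$, and $\sigma\gtrsim1$.
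\end{proof}

We now improve each of our two lower bounds for $e(s,R)$ by an unbounded factor.

\begin{Lem}\label{L:log}
For $s_0\le s\le R$ we have $e(s,R)\gtrsim (s/R)\log(R/s)$.
\end{Lem}

\begin{proof}
Let $\gamma$ be a random crossing of $(v,R)$. By Lemma \ref{L:thin} we may assume that $R/s$ is large. We may also assume that the second alternative of Lemma \ref{L:geodesic} holds, with geodesic $g$. Consider the scales $u=4^js$ with $j\ge0$ and $20u\le R$, and put
$$Y_u=\{z\in N_u:\ 9u\le\dist(z,g)\le11u\}.$$
Then $|Y_u|\lesssim R/u$. The path $\gamma$ ends at distance at least $R/2\ge10u$ from $g$. So if it comes within $s$ of $g$, it has a vertex at distance exactly $10u$ from $g$. Hence $\sum_{Y_u}p_u\ge c_1$, which gives $\sum_{Y_u}p_u^2\gtrsim u/R$. By Lemmas \ref{L:refine} and \ref{L:thin},
$$\sum_{y\in Y_u^+}p_s(y)^2\gtrsim\frac su\cdot\frac uR=\frac sR .$$
The points of $Y_u^+$ are at distance between $5u$ and $15u$ from $g$. These sets are therefore disjoint for different $u$, and there are $\gtrsim\log(R/s)$ of them.
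\end{proof}

\begin{Lem}\label{L:gain}
For all $\epsilon,A>0$ there is an integer $L\ge3$ such that, whenever $s\ge s_0$ and $V(Ls)\ge L^{2+\epsilon}V(s)$,
$$e(s,Ls)\ge A\,L^2\,\frac{V(s)}{V(Ls)} .$$
\end{Lem}

\begin{proof}
We take $L=\Lambda^m$, with integers $\Lambda\ge3$ and $m$ to be chosen. No implied constant below depends on $\Lambda$ or $m$. Let $R=Ls$ and let $\gamma$ be a random crossing of $(v,R)$. Put
$$u_j=\Lambda^js,\qquad M_j=V(u_{j+1})/V(u_j),\qquad\theta=\Lambda^{-1-\epsilon/4}.$$
Call $j\in\{0,\dots,m-2\}$ \emph{good} if $M_j\ge\Lambda^{2+\epsilon/2}$. We have $M_j\le\Lambda^D$ and $M_0\cdots M_{m-1}\ge\Lambda^{(2+\epsilon)m}$. So the number $J$ of good indices is at least $\epsilon m/(2D)-1$.

Fix a good $j$, and write $u=u_j$, $w=u_{j+1}$. Note that $\gamma$ has diameter at least $6w$, and that $\Lambda+\sqrt{M_j}\le2\theta M_j$. For each $x\in N_w$ with $p_w(x)>0$, apply Lemma \ref{L:thin} to the crossing $\gamma^x$ of $(x,w)$, at scale $u$. By \eqref{e:cond} we obtain $Z_x\subset N_u\cap B(x,4w)$ with
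$$|Z_x|\lesssim\theta M_j,\qquad\sum_{z\in Z_x}p_u(z)\gtrsim p_w(x).$$
Let $Y_j=\bigcup_xZ_x$ and $S_j=\{y\in N_s:\dist(y,Y_j)\le4u\}$. The sets $Z_x$ have bounded overlap, so \eqref{e:length} gives $\sum_{Y_j}p_u\gtrsim R/w$. By Lemma \ref{L:refine},
\begin{equation}\label{e:heavy}
\sum_{y\in S_j}p_s(y)\gtrsim\frac us\cdot\frac Rw=\frac L\Lambda .
\end{equation}

On the other hand $S_j$ is sparse. All the points $x$ lie in $B(v,4R)$, so \eqref{e:net} gives
$$|Y_j|\lesssim\theta\,\frac{V(R)}{V(u_j)},\qquad |S_j|\lesssim\theta\,\frac{V(R)}{V(s)} .$$
If $B$ is any ball of radius $r\ge w$, only $\lesssim V(r)/V(w)$ points $x$ contribute to $S_j\cap B$. Each contributes $\lesssim\theta M_jV(u)/V(s)$ points. Hence
\begin{equation}\label{e:sparse}
|S_j\cap B|\lesssim\theta\,V(r)/V(s)\qquad(r\ge u_{j+1}).
\end{equation}
Let $i<j$ be good. The set $S_j$ is covered by $|Y_j|$ balls of radius $4u_j\ge u_{i+1}$. Applying \eqref{e:sparse} to $S_i$ in each of them, we get
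$$|S_i\cap S_j|\lesssim\theta^2\,V(R)/V(s).$$

Let $f$ be the sum of the indicator functions of the sets $S_j$, for good $j$. We have shown that
$$\sum_yf(y)p_s(y)\gtrsim\frac{JL}{\Lambda},\qquad
\sum_yf(y)^2\lesssim(J\theta+J^2\theta^2)\frac{V(R)}{V(s)} .$$
By Cauchy--Schwarz,
$$\En_s(\gamma)\gtrsim L^2\,\frac{V(s)}{V(R)}\cdot\frac1{\Lambda^2\theta/J+\Lambda^{-\epsilon/2}} .$$
The last factor becomes as large as we wish if we choose first $\Lambda$ and then $m$ large.
\end{proof}

\begin{Thm}\label{T:res}
Let $\Gamma$ be a doubling graph which is planar, or more generally satisfies $(*)$. There is $\delta>0$ such that $\Res(v,n)\gtrsim n^{\delta-1}$ for all $v$ and $n$. If moreover $V(n)\gtrsim n^d$ with $d>2$, then $\delta$ can be chosen so that also $\Res(v,n)\gtrsim n^{2+\delta}/V(n)$.
\end{Thm}

In the second statement the constants also depend on $d$ and on the constant in the volume bound.

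\begin{proof}
For bounded $n$ the claims follow from the bound on the degrees, so let $n\ge3s_0$. The unit current flow across the annulus is acyclic. It is therefore represented by a random crossing $\gamma$ of $(v,n)$, which uses each edge with probability equal to the absolute value of the current through it \cite[Section 3.1]{LP}. So $\Res(v,n)$ is the sum of the squares of these probabilities. Each $p_{s_0}(z)$ is at most the sum of these probabilities over the boundedly many edges meeting $B(z,s_0)$. Hence
$$\Res(v,n)\gtrsim\En_{s_0}(\gamma)\ge e(s_0,n).$$

Let $L\ge3$ and $n_k=L^ks_0$. By \eqref{e:mult} there is $c>0$, independent of $L$, such that
\begin{equation}\label{e:product}
e(s_0,n_k)\ge c^k\prod_{i<k}e(n_i,n_{i+1})\qquad(k\ge1).
\end{equation}
If $3n_k\le n<3n_{k+1}$, then \eqref{e:mult} and \eqref{e:trivial} give $e(s_0,n)\gtrsim e(s_0,n_k)$, with a constant depending on $L$. So it suffices to bound $e(s_0,n_k)$ for one suitable $L$.

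By Lemma \ref{L:log} we can choose $L$ so that $c\,e(n_i,n_{i+1})\ge2/L$ for all $i$. Then $e(s_0,n_k)\ge2^kL^{-k}$. This is the first claim, with $\delta=\log_L2$.

For the second claim let $\epsilon=(d-2)/2$, and let $c'\le1$ be the constant in \eqref{e:trivial}. Choose $A\ge1$ with $cc'A^{\epsilon/D}\ge2$, and take $L$ from Lemma \ref{L:gain}. Let $k'$ be the number of $i<k$ with $V(n_{i+1})\ge L^{2+\epsilon}V(n_i)$. Then
$$L^{dk}\lesssim V(n_k)/V(s_0)\le L^{Dk'+(2+\epsilon)k},$$
so $k'\ge\epsilon k/D-O(1)$. In \eqref{e:product}, use Lemma \ref{L:gain} for these $k'$ factors and \eqref{e:trivial} for the others. We obtain
$$e(s_0,n_k)\ge(cc')^kA^{k'}L^{2k}\frac{V(s_0)}{V(n_k)}\gtrsim2^k\,\frac{n_k^2}{V(n_k)} .$$
This is the second claim, with $\delta=\log_L2$ for the new value of $L$. The smaller of the two values of $\delta$ works for both claims.
\end{proof}

\section{Resistance and speed}

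For a function $f$ and an edge $e$, write $\nabla f(e)$ for the difference of the values of $f$ at the ends of $e$. By the Dirichlet principle, for each $z$ and $n$ there is a function $\psi_z$ with values in $[0,1]$, equal to $1$ on $B(z,n)$ and to $0$ at distance at least $3n$ from $z$, such that
$$\sum_e\nabla\psi_z(e)^2=1/\Res(z,n).$$
The following estimate does not use planarity.

\begin{Prop}\label{P:walk}
Let $\Gamma$ be a doubling graph. Suppose that $n$ and $Q$ satisfy $\Res(z,n)\ge1/Q$ for all $z$. Then for all $v$ and all $t\ge2$,
$$\E_v\dist(v,X_t)\lesssim n+n\log t\,\sqrt{Q\Big(n+\frac t{V(n)}\Big)} .$$
\end{Prop}

\begin{proof}
Give each edge the length
$$\omega(e)=\Big(\sum_{z\in N_n}\nabla\psi_z(e)^2\Big)^{1/2}\lesssim1,$$
and let $f(x)$ be the $\omega$-distance from $v$ to $x$. If $\dist(x,y)\ge4n$, there is $z\in N_n$ with $\psi_z(x)=1$ and $\psi_z(y)=0$. So every path from $x$ to $y$ has $\omega$-length at least $1$. Cutting a path from $v$ at its first visits to the spheres of radii $4n,8n,\dots$ about $v$, we see that
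\begin{equation}\label{e:f}
\dist(v,x)\le4n(f(x)+1).
\end{equation}

Put
$$\rho_k(x)=\frac{\Pb_v(X_k=x)}{\deg x},\qquad H_k=-\sum_x\deg(x)\rho_k(x)\log\rho_k(x).$$
Then $H_0\ge0$. By Jensen's inequality $H_t\le\log\sum_{x\in B(v,t)}\deg x\lesssim\log t$. The functions $(x,y)\mapsto\rho_k(x)$ and $(x,y)\mapsto\rho_{k+1}(y)$ are probability measures on directed edges. Since $\sum_{x\sim y}\rho_k(x)=\deg(y)\rho_{k+1}(y)$, their relative entropy is $H_{k+1}-H_k$. Relative entropy dominates the squared Hellinger distance, so
$$\sum_{(x,y)}\Big(\sqrt{\rho_k(x)}-\sqrt{\rho_{k+1}(y)}\Big)^2\le H_{k+1}-H_k .$$
Let $\varphi_k=\sqrt{\rho_k+\rho_{k+1}}$. By the triangle inequality in $\mathbb R^2$, the quantity $(\varphi_k(x)-\varphi_k(y))^2$ is at most the sum of the terms above for $(x,y)$ and $(y,x)$. Hence the energies $I_k=\sum_e\nabla\varphi_k(e)^2$ satisfy
\begin{equation}\label{e:entropy}
\sum_{k<t}I_k\le H_t\lesssim\log t .
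\end{equation}

Since $|\nabla f|\le\omega$, summation by parts and Cauchy--Schwarz give
$$\E_vf(X_{k+2})-\E_vf(X_k)=-\sum_e\nabla(\varphi_k^2)(e)\,\nabla f(e)\le\sqrt{I_kW_k},$$
where
$$W_k=\sum_{e=\{x,y\}}\omega(e)^2\big(\varphi_k(x)+\varphi_k(y)\big)^2\le4Q\sum_{z\in N_n}\max_{B(z,3n)}\varphi_k^2 .$$
Any two vertices of the ball $B=B(z,3n)$ are joined by a simple path in $B$ of length at most $6n$. Comparing the maximum of $\varphi_k$ on $B$ with its minimum, we get
$$\max_B\varphi_k^2\le\frac2{|B|}\sum_{x\in B}\varphi_k(x)^2+12n\sum_{e\subset B}\nabla\varphi_k(e)^2 .$$
These balls have bounded overlap, and $\sum_x\varphi_k(x)^2\le2$. Therefore
$$W_k\lesssim Q\big(V(n)^{-1}+nI_k\big).$$
Now sum over $k\le t-2$ with $k\equiv t\pmod2$. Using $f(X_0)=0$, $f(X_1)\lesssim1$, Cauchy--Schwarz and \eqref{e:entropy}, we obtain
$$\E_vf(X_t)\lesssim1+\sqrt{\log t}\,\sqrt{Q\big(t/V(n)+n\log t\big)} .$$
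Together with \eqref{e:f} this proves the proposition.
\end{proof}

\begin{Thm}\label{T:speed}
Let $\Gamma$ be a doubling graph which is planar, or more generally satisfies $(*)$. Suppose that $V(n)\gtrsim n^d$, where $d>2$. Then there are $\alpha<\alpha(d)$ and $C$ such that for every vertex $v$ and every $t\ge1$,
$$\E_v\max_{k\le t}\dist(v,X_k)\le Ct^\alpha .$$
\end{Thm}

\begin{proof}
Given $t\ge2$, let $n$ be the least integer with $nV(n)\ge t$. Then $nV(n)\asymp t$, so
$$t^{1/(D+1)}\lesssim n\lesssim t^{1/(d+1)} .$$
By Theorem \ref{T:res}, Proposition \ref{P:walk} applies with $Q\asymp n^{-\delta}\min\{n,\,V(n)/n^2\}$. It gives
$$\E_v\dist(v,X_t)\lesssim n+n^{-\delta/2}\min\big\{n^2,\ \sqrt{nV(n)}\big\}\log t .$$
The minimum is $\lesssim t^{\alpha(d)}$, the factor $n^{-\delta/2}$ is at most a negative power of $t$, and $1/(d+1)<\alpha(d)$. So there are $0<\alpha<\alpha(d)$ and $C_0\geq 1$ such that $\E_v\dist(v,X_k)\le C_0k^\alpha$ for all $v$ and $k$.

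The passage to the maximum is standard. Put $r=C_0t^\alpha$, and let $\tau$ be the first time that $\dist(v,X_\tau)\ge8r$. By the strong Markov property and Markov's inequality,
$$\tfrac34\,\Pb_v(\tau\le t)\le\Pb_v\big(\dist(v,X_t)\ge4r\big)\le\tfrac14 .$$
Thus $\Pb_v(\tau\le t)\le1/3$ for every $v$. Applying the strong Markov property repeatedly,
\begin{equation}\label{e:tail}
\Pb_v\Big(\max_{k\le t}\dist(v,X_k)\ge j(8r+1)\Big)\le3^{-j}\qquad(j\ge1).
\end{equation}
Summing over $j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:uni}]
The constants in Theorem \ref{T:res} are deterministic here. The transition operator is self-adjoint, and $1-\lambda^t\le t(1-\lambda)$ for $\lambda\in[-1,1]$. Hence
$$\sum_x\deg(x)\,\E_x\big(\psi_z(X_t)-\psi_z(x)\big)^2\le2t/\Res(z,n).$$
With $F(x)=\Pb_x(\dist(x,X_t)\ge4n)$, it follows that
$$\sum_{x\in B(z,n)}F(x)\lesssim t\,n^{\min\{1,d-2\}-\delta}.$$
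By the mass transport principle, $\E[F(o)V(o,n)]=\E\sum_{x\in B(o,n)}F(x)$. So $\E F(o)\lesssim tn^{-\beta}$, where $\beta=\max\{2,d-1\}+\delta$. Summing $\min\{1,tn^{-\beta}\}$ over $n$ gives $\E\dist(o,X_t)\lesssim t^{1/\beta}$.
\end{proof}

\noindent{\bf Remarks:}
\medskip

\noindent
1. By \eqref{e:tail} and the Borel--Cantelli lemma along $t=2^k$, the walk almost surely satisfies $\max_{k\le t}\dist(v,X_k)=O(t^\alpha\log\log t)$.
\medskip

\noindent
2. A graph with an excluded finite minor satisfies $(*)$, and $(*)$ is invariant under quasi-isometries \cite{GP}. So Theorem \ref{T:speed} applies, under the same growth assumptions, to every graph quasi-isometric to one with an excluded minor. Put differently, if the walk on a graph of uniform growth of degree $d>2$ is not subdiffusive, then the graph has $\kappa$-fat $K_{h,h}$ minors for all $\kappa$ and $h$.

\section{Examples}

\begin{Thm}\label{T:sharp}
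For every $d>2$ and $\alpha<\alpha(d)$ there is a planar graph $\Gamma$ of uniform growth of degree $d$, with a vertex $o$, such that $\E_o\dist(o,X_t)\gtrsim t^\alpha$ for all $t\ge1$.
\end{Thm}

\begin{proof}
We build a graph $\Gamma_0$ on which the walk is nearly diffusive and whose growth exponent is just below $\min\{d,3\}$. We then supply the missing volume by attaching trees which the walk seldom enters deeply. Let $b=2^\beta\ge4$ be a large power of two, and put
$$m=\lfloor b^{\min\{d,3\}-2}\rfloor\ge2,\quad a_+=b-1+m,\quad a_-=b-1+\frac1m,\quad\nu=bma_- .$$
Then $a_+\le2b$, $a_-<b$ and $1<\nu<b^d$. Also $q=\log_b\nu$ tends to $\min\{d,3\}$ as $b\to\infty$. In this proof implied constants may depend on $b$ and $d$.

\medskip\noindent\emph{The graph $\Gamma_0$.}
For $i\ge0$ let $h(i)=m^{k(i)}$, where $k(i)$ is the number of digits equal to $1$ in the base $b$ expansion of $i$. Note that $|k(i+1)-k(i)|\le1$. Tile a half plane by the \emph{cells}
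$$[i,i+1]\times[jh(i),(j+1)h(i)],\qquad i\ge0,\ j\in\mathbb Z .$$
We say that this cell lies in \emph{column} $i$. The vertices of $\Gamma_0$ are the cells, and two cells are adjacent if they share a boundary segment. This graph is planar and has degrees at most $2m+2$.

On the interval $I=[ab^n,(a+1)b^n)$ we have $h(ab^n+i)=h(a)h(i)$. Therefore
$$\max_Ih=h(a)m^n,\qquad\sum_Ih=h(a)a_+^n,\qquad\sum_I\frac1h=\frac{a_-^n}{h(a)} .$$
Cut the strip above $I$ at the heights which are multiples of $h(a)(bm)^n$, and call the pieces \emph{$n$-boxes}. The boxes of different sizes are nested, and an $n$-box consists of exactly $\nu^n$ cells. Its diameter is at most $3b^n$: one can move horizontally to the column with the tallest cells, which has $b^n$ cells in the box, then vertically, and then horizontally again.

A ball of radius $b^n$ meets boundedly many $n$-boxes. Indeed, if its centre lies above $I$, the ball lies above $I$ and the neighbouring intervals. There all cells have height at most $h(a)m^{n+1}$, and all $n$-boxes have height at least $h(a)(bm)^n/m$.

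\medskip\noindent\emph{The trees.}
Choose $r_k\in\{\lfloor2^d\rfloor,\lceil2^d\rceil\}$ so that $r_1\cdots r_k\asymp2^{dk}$. Let $T_0$ be an edge, and call its ends terminals. To form $T_k$, take $r_k$ copies of $T_{k-1}$ and glue them together at one terminal each. The terminals of $T_k$ are the free terminals of two of the copies.

The tree $T_k$ has bounded degrees, $\asymp2^{dk}$ edges and diameter $2^k$. Its terminals are leaves at distance $2^k$. For $j\le k$ it is a union of copies of $T_j$ meeting only at terminals. A ball of radius $2^j$ contains one of these copies and meets boundedly many. So balls of radius $r\le2^k$ in $T_k$ have $\asymp r^d$ vertices.

For each $n\ge1$ and each $n$-box above $[ab^n,(a+1)b^n)$, choose one of the $(bm)^n$ cells of the box in column $ab^n+2b^{n-1}$. Call it a \emph{root of level $n$}, and attach to it a copy of $T_{\beta n}$ by a terminal. The choice of roots is specified below. The resulting graph $\Gamma$ is planar. The column of a root determines its level, so $\Gamma$ has bounded degrees.

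\medskip\noindent\emph{Growth.}
Let $x\in\Gamma_0$. The ball $B(x,4b^j)$ contains a tree of level $j$, so it has $\gtrsim b^{dj}$ vertices. For the upper bound, consider a $j$-box. It has $\nu^j$ cells, and it contains $\nu^{j-n}$ roots of each level $n\le j$. Since $\nu<b^d$, these cells and trees have $\lesssim b^{dj}$ vertices in total. A root of level greater than $j$ can lie only in the leftmost column of the box. That column determines the level, so there is at most one such root. Its tree has $\lesssim b^{dj}$ vertices within distance $b^j$ of the root. Hence $V(x,b^j)\lesssim b^{dj}$.

If $x$ lies in an attached tree, the upper bound follows by adding a ball in that tree to a ball about its root. The lower bound comes from the tree when the radius is at most twice its diameter, and from a ball about its root otherwise. So $\Gamma$ has uniform growth of degree $d$, for any choice of roots.

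\medskip\noindent\emph{Visits to roots.}
Let $o$ be a cell in column $0$. The column of the walk on $\Gamma_0$ is a reversible birth and death chain. It has resistance $\min\{h(i),h(i+1)\}$ between $i$ and $i+1$, and stationary weight $\asymp1/h(i)$ at $i$. Run the walk on $\Gamma_0$ from $o$ until it reaches column $b^N$. The expected number of visits to column $i<b^N$ is the weight of $i$ times the resistance from $i$ to $b^N$, so it is $\lesssim a_+^N/h(i)$. The expected number of steps is therefore $\lesssim(a_+a_-)^N$.

Let $U_{N,n}$ be the expected number of visits to roots of level $n$ during this run. It vanishes for $n>N$. If each root is chosen uniformly among its $(bm)^n$ candidates, the average of $U_{N,n}$ over these choices is
$$\lesssim\sum_{a<b^{N-n}}(bm)^{-n}\frac{a_+^N}{h(a)}=(a_+a_-)^N\nu^{-n}.$$
Put $\Theta_N=N^3(a_+a_-)^N$. The sum $\sum_N\sum_{n\le N}U_{N,n}\nu^n/\Theta_N$ has finite average. So we can fix the roots in such a way that
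$$U_{N,n}\lesssim\Theta_N\nu^{-n}\qquad\text{for all }N,n\geq 1.$$

\medskip\noindent\emph{Hitting times.}
The walk on $\Gamma$ is obtained from the walk on $\Gamma_0$ by inserting, at each visit to a root, a geometric number of independent excursions into its tree. This number has mean at most $1$. An excursion into a tree of level $n$ has mean length $\asymp b^{dn}$, namely twice the number of edges.

Let $\ell\ge1$. In a tree of level $n>\ell$ the root is a terminal of a copy of $T_{\beta\ell}$. Stop an excursion if it reaches the other terminal of this copy. This happens with probability $b^{-\ell}$, and the possibly stopped excursion has mean length $\lesssim b^{d\ell}$.

Let $\tau_N$ be the time at which the walk on $\Gamma$ reaches column $b^N$. The probability that some excursion before $\tau_N$ is stopped is
$$\lesssim\sum_{n>\ell}\Theta_N\nu^{-n}b^{-\ell}\lesssim\Theta_N(\nu b)^{-\ell}.$$
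Choose $\ell$ with $(\nu b)^\ell\asymp\Theta_N$ so that this probability is at most $1/4$. The total length of the steps in $\Gamma_0$ and of the possibly stopped excursions has mean
$$\lesssim\Theta_N\Big(1+\sum_{n\ge1}\nu^{-n}b^{d\min\{n,\ell\}}\Big)\lesssim\Theta_N(b^d/\nu)^\ell\asymp b^{(d+1)\ell}\asymp\Theta_N^{(d+1)/(q+1)}.$$
Recall that $a_+a_-\le2b^2$, and note that $2(d+1)/(q+1)\to1/\alpha(d)$ as $b\to\infty$. So, given $\eta>0$, for large $b$ Markov's inequality gives a constant $C$ such that
$$\Pb_o(\tau_N\le t_N)\ge\tfrac12\quad\text{for all $N$, where } t_N=Cb^{N(1/\alpha(d)+\eta)} .$$

\medskip\noindent\emph{Displacement.}
On column $i$, and on the trees attached to it, define
$$F=\sum_{j<i}\min\{h(j),h(j+1)\}.$$
This function is subharmonic on column $0$ and harmonic elsewhere, so $F(X_t)$ is a nonnegative submartingale. Also $i\le F\lesssim i^{\log_b(2b)}\le i^{1+\eta}$ when $b$ is large. Optional stopping gives $\E_oF(X_t)\ge b^N/2$ for $t\ge t_N$. Since $\dist(o,X_t)\le t$, we have $F(X_t)\lesssim t^\eta\dist(o,X_t)$. Taking the largest $N$ with $t_N\le t$, we conclude that
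$$\E_o\dist(o,X_t)\gtrsim t^{\frac1{1/\alpha(d)+\eta}-\eta}\qquad(t\ge t_1).$$
For small $\eta$ the exponent exceeds $\alpha$. The finitely many times $1\le t<t_1$ affect only the constant.
\end{proof}

\section{Further comments}

The questions in the last section of \cite{BP} on recurrence, on complements of balls and on sphere packings were answered by counterexamples in \cite{EL,EL2}. The subdiffusivity conjecture is true, but only narrowly: by Theorem \ref{T:sharp}, neither $\alpha(d)-\alpha$ nor the exponent $\delta$ of Theorem \ref{T:res} can be bounded below in terms of $d$ alone. Our proof makes them depend on the doubling constant, and we have not tried to optimise this dependence. What is its true order?
\medskip

We used doubling to compare balls with different centres. Suppose only that $\Gamma$ is planar and that $n^d\lesssim V(v,n)\lesssim n^{D}$ for all $v$ and $n$, with $d>3$ and $D$ arbitrary. Is the displacement still at most $t^{2/(d+1)+o(1)}$?
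\medskip

The graphs of Theorem \ref{T:sharp} have many cut vertices. Can the exponent $2/(d+1)$ be approached by triangulations of the plane in which the complement of every ball is connected?

\end{document}
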